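\documentclass{article}
\usepackage{amsmath,amssymb}

\begin{document}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\R}{\mathbb{R}}

\title{Complete Riemannian Manifolds without Injective Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a complete non-compact Riemannian manifold need not contain an
injective geodesic. For every $n\geq 3$ there is a smooth complete metric of
finite volume on $\R^n$ in which each geodesic either crosses itself or is a
great circle of one totally geodesic hypersphere. We also show that an
injective geodesic exists, whatever the complete metric, if some neighborhood
of an end fails to carry the fundamental group.
\end{abstract}

%AMS Classification # 53C22

\section{Introduction}

Does every complete non-compact Riemannian manifold contain a geodesic,
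defined for all time, that never passes twice through the same point? Each
point of such a manifold is the start of a minimizing ray, but the backward
extension of a ray may meet itself. If the manifold has two or more ends, a
limit of minimizing segments gives an injective geodesic. The difficulty lies
with manifolds that have one end, and $\R^n$ is the basic case.

In dimension two the subject goes back to Cohn-Vossen \cite{CV}. He proved
that a complete plane of positive curvature has an injective geodesic, and he
asked whether every complete plane has a geodesic that leaves each compact set
in both directions. Bangert \cite{B} showed that it does. For existence results
and questions about injective geodesics on planes, see \cite{B}, \cite{CD} and
\cite{BS}. The work closest to ours is that of Bangert and Suhr \cite{BS}, who
perturbed a surface of revolution with a contracting end to obtain a complete
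plane with only two injective geodesics. In higher dimensions a curve has more
room to avoid itself, so one might expect injective geodesics to be easier to
find. We will prove that they can be absent altogether. For each $n\geq 3$ we
construct a complete metric of finite volume on $\R^n$ with no injective
geodesic. To our knowledge, no complete non-compact example was previously
known in any dimension.

There is a parallel question for a ball with strictly convex boundary. Such a
ball has {\em orthogonal chords}, that is, geodesic segments perpendicular to
the boundary at both ends \cite{Bos}. Simple ones exist for every such metric
in dimension two \cite{Ko}, and for generic ones in higher dimensions
\cite{Ra}. Our example contains a ball in which all of them cross themselves.
It also contains simple closed geodesics, so it does not decide whether every
closed Riemannian manifold has a simple closed geodesic.

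All metrics in this paper are smooth. A {\em geodesic} has unit speed and is
defined on all of $\R$, unless we speak of a segment or a half of one. It
{\em crosses itself} if it passes twice through some point with linearly
independent velocities. We fix $n\geq 3$ and put $m=n-1$. We write $B$ for the
closed unit ball of $\R^n$ and $S$ for its boundary, and we identify vectors
and covectors on $S$ by means of the round metric $g_0$.

The obvious way to produce an injective geodesic is to minimize length among
essential loops based far out in an end. Section~2 shows that this works when
there are such loops. On $\R^n$ there are none. Our example has a rotationally
symmetric contracting end, which, as in \cite{BS}, forces all non-radial
geodesics to meet themselves. What remains is to build a convex ball that traps
no geodesic and whose orthogonal chords all cross themselves. We first arrange
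that every geodesic normal to the boundary is an orthogonal chord, as happens
for a body of constant width; manifolds with this property are studied in
\cite{LPS}. We make a one-parameter family of these chords cross themselves,
and then perturb so that only $n$ members of that family remain orthogonal. The
last step uses the familiar relation between orthogonal chords and critical
points of even functions on the sphere, see \cite{GGP}.

\section{Shortest essential loops}

This section gives a topological condition that forces an injective geodesic.
The proof adapts the cut and paste argument of Adams, Hass and Scott
\cite{AHS}. It is not needed for the construction that follows.

\begin{prop}
Let $M$ be a complete connected Riemannian manifold, let $C\subset M$ be
compact, and let $U$ be an unbounded component of $M\setminus C$. If
$\pi_1(U)\to\pi_1(M)$ is not onto, then $M$ has an injective geodesic.
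\end{prop}

{\bf Proof:} Choose $x_j\in U$ with $d(x_j,C)\to\infty$, and let $G_j$ be the
image of $\pi_1(U,x_j)$ in $\pi_1(M,x_j)$. Let $\gamma_j$ be a shortest loop at
$x_j$ whose class is not in $G_j$. It is a geodesic segment that meets $C$, and
we parametrize it so that $\gamma_j(0)\in C$. After passing to a subsequence,
$\gamma_j$ converges to a geodesic $\gamma$.

Suppose that $\gamma(t_1)=\gamma(t_2)$ with $t_1<t_2$. Then
$\gamma'(t_2)\neq-\gamma'(t_1)$, for otherwise $\gamma'$ would vanish at
$(t_1+t_2)/2$. Cut $\gamma_j$ at $t_1$ and $t_2$ to write $\gamma_j=acb$, and
let $e$ be a minimizing segment from $\gamma_j(t_1)$ to $\gamma_j(t_2)$. The
length of $e$ tends to zero. Put $\lambda=aeb$ and $\mu=aec^{-1}eb$. For large
$j$ the loop $\lambda$ is shorter than $\gamma_j$. The length of $\mu$ exceeds
that of $\gamma_j$ by an amount tending to zero. But
$d(\gamma(t_1-\delta),\gamma(t_2-\delta))<2\delta$ for a small fixed
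$\delta>0$, so a homotopy in a small ball shortens $\mu$ by a definite amount.
Hence the classes of $\lambda$ and $\mu$ both lie in $G_j$. Since $\gamma_j$ is
homotopic to $\lambda\mu^{-1}\lambda$, this contradicts the choice of
$\gamma_j$.

\section{Families of lines in the ball}

Here we construct a family of lines through $B$ which is unchanged when the
lines are reversed. We then find a mechanical system on $S$ that brings the two
ends of one of the lines together.

Let $u$ be a smooth function on $S$ with $|\nabla u|<1/2$. For $\theta\in S$,
consider the oriented line
\[
\ell^u_\theta(\tau)=\tau\theta+\nabla u(\theta).
\]
Differentiating $\langle\theta,\nabla u(\theta)\rangle=0$ shows that, as a map
of $(\tau,\theta)$, this family satisfies
\begin{equation}\label{normal}
\langle\partial_\tau\ell^u,d\ell^u\rangle=d\tau-du .
\end{equation}
The line $\ell^u_{\theta'}$ is the reverse of $\ell^u_\theta$ exactly when
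$\theta'=-\theta$ and $\nabla u(-\theta)=\nabla u(\theta)$ as vectors in
$\R^n$. If $u=h+k$ with $h$ odd and $k$ even, the second condition says that
$\nabla k(\theta)=0$.

Put $\beta=|\nabla u(\theta)|$. The line $\ell^u_\theta$ leaves $B$ at the
point $x=\sqrt{1-\beta^2}\,\theta+\nabla u(\theta)$. Let $p$ be the component
of its velocity tangent to $S$ there, and write $\Lambda^u(\theta)=(x,p)$. The
vector $p$ has length $\beta$ and points along the great circle from $x$ toward
$\theta$. Free motion on $S$ for time $t$, starting from $(x,p)$, therefore
ends at
\begin{equation}\label{free}
z_t(\theta)=\exp_\theta\Bigl(\Bigl(\frac{\arcsin\beta}{\beta}-t\Bigr)
\nabla u(\theta)\Bigr).
\end{equation}
In particular $z_0(\theta)=x$. Let $U$ be the set of points of $S$ which have
exactly one preimage under $z_0$, with $dz_0$ invertible at that preimage.
Since $S$ is compact, $U$ is open. Over $U$ the set $\Lambda^u(S)$ is the graph
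of a 1-form $\eta$, and $\eta$ is closed by (\ref{normal}).

The next lemma is a flat model for (\ref{free}). It is the first place where we
need $m\geq 2$.

\begin{lem}\label{flat}
There is a smooth compactly supported function $H$ on $\R^m$ for which the maps
$F_\tau(q)=q+\tau\nabla H(q)$ have the following properties.
\begin{enumerate}
\item $F_{-1}$ is a diffeomorphism.
\item $F_1(0)=0$. Each point of the hyperplane $\Pi=\{q_2=0\}$ has exactly one
preimage under $F_1$, and $dF_1$ is invertible there.
\item There are $\tau_0\in(0,1)$ and $q^*\neq 0$ such that
$F_{\tau_0}(q^*)=F_{\tau_0}(0)$ and $dF_{\tau_0}(0)$ is invertible.
\end{enumerate}
\end{lem}

{\bf Proof:} Let $\bar q$ denote $q$ with its second coordinate deleted. Choose
a smooth function $\chi(\bar q)\in[0,1]$ which equals 1 near $(1,0,\dots,0)$
and is supported within distance $1/2$ of that point. Choose a smooth compactly
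supported function $\zeta$ on $\R$ which equals 1 near 1 and has
$|\zeta'|\leq 1/4$. Set
\[
\psi(q)=q_2+\chi(\bar q)(2q_1-4)\zeta(q_2),\qquad
w(q)=\tfrac12\bigl(|\bar q|^2+\psi(q)^2\bigr).
\]
Then $\partial_2\psi\geq 1/4$, and $w=|q|^2/2$ both near the origin and outside
some ball $|q|\leq\rho$ with $\rho>2$. At $q^*=(1,1,0,\dots,0)$ we have
$\psi=-1$ and $\nabla\psi=(2,1,0,\dots,0)$, so that $\nabla w(q^*)=-q^*$.

Let $c$ be the maximum of $w$ on $|q|\leq\rho$. Choose $\epsilon\in(0,1)$ with
$\epsilon\,\mathrm{Hess}\,w<2I$ everywhere. Since $\int^\infty dv/v$ diverges,
there is a smooth function $\Omega$ with $\Omega(v)=\epsilon v$ for $v\leq c$,
with $\Omega'(v)=1$ for large $v$, and with
\[
\epsilon\leq\Omega'\leq 1,\qquad 0\leq 2v\,\Omega''(v)<1 .
\]
Let $H=\Omega(w)-|q|^2/2$, less the constant that makes it compactly supported.
Thus $F_\tau(q)=(1-\tau)q+\tau\,\Omega'(w)\nabla w$.

Where $w\leq c$, the Hessian of $\Omega(w)$ is $\epsilon\,\mathrm{Hess}\,w$.
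Where $w>c$, we have $w=|q|^2/2$, and this Hessian is at most
$(\Omega'+2w\Omega'')I$. In both cases it is less than $2I$. So $F_{-1}$ is the
gradient of a function with positive definite Hessian. It is also the identity
outside a compact set, and (1) follows.

The second coordinate of $F_1$ is $\Omega'(w)\psi\,\partial_2\psi$. Hence
$F_1^{-1}(\Pi)$ is the hypersurface $\psi=0$, which is a graph over $\bar q$.
On it $F_1$ is given by $\bar q\mapsto\Omega'(|\bar q|^2/2)\,\bar q$, and this
is a diffeomorphism onto $\Pi$. At points of this hypersurface, the second
coordinate of $\partial_2F_1$ is $\Omega'(w)(\partial_2\psi)^2>0$. This proves
(2).

Finally take $\tau_0=1/(1+\epsilon)$. Then
$F_{\tau_0}(q^*)=(1-\tau_0-\tau_0\epsilon)q^*=0$, while near the origin
$F_{\tau_0}$ is a positive multiple of the identity. This proves (3).

\begin{lem}\label{sphere}
There is an odd function $h$ on $S$ with $|\nabla h|<1/2$, together with
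distinct points $\theta_1,\theta_2\in S$ and a time $t_0\in(0,1)$, such that
the following hold for $u=h$.
\begin{enumerate}
\item $z_1$ is a diffeomorphism.
\item $z_0(-\theta_1)$ and $z_0(\theta_2)$ lie in the same component of $U$.
\item $z_{t_0}(\theta_1)=z_{t_0}(\theta_2)$, and $dz_{t_0}(\theta_2)$ is
invertible.
\end{enumerate}
\end{lem}

{\bf Proof:} Let $Q\subset\R^m$ be a closed ball about the origin whose
interior contains $F_\tau(\mathrm{supp}\,H)$ for all $|\tau|\leq 1$. Fix
$e\in S$ and identify $T_eS$ with $\R^m$. For small $\delta>0$, the charts
$q\mapsto\pm\exp_e(\delta q)$ carry $Q$ to disjoint balls $Q_\pm$ in $S$.
Define $h=\pm\delta^2H$ on $Q_\pm$ and $h=0$ elsewhere. This function is odd.

As $\delta\to 0$, the metric $\delta^{-2}g_0$ converges smoothly in these
charts to the Euclidean metric. The $g_0$-gradient of $h$ converges smoothly to
$\pm\nabla H$, and $\beta^2$ converges smoothly to zero. By (\ref{free}), the
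restriction of $z_t$ to $Q_\pm$ converges in $C^1$ to $F_{\pm(1-t)}$, uniformly
for $0\leq t\leq 1$. So for small $\delta$, the map $z_t$ sends each of $Q_+$
and $Q_-$ into itself. It is the identity off the support of $h$. Since $F_0$
is the identity, (1) follows.

By Lemma~\ref{flat}(1), $z_0$ is a diffeomorphism of $Q_-$ for small $\delta$.
Hence $U$ contains the connected set $S\setminus Q_+$, and $z_0(-\theta)$ lies
in this set whenever $\theta\in Q_+$. By Lemma~\ref{flat}(2), compactness and
the inverse function theorem, there is a fixed connected neighborhood of
$\Pi\cap Q$ in $Q$ whose image in $Q_+$ lies in $U$ for all small $\delta$.
This image reaches $\partial Q_+$, so it lies in the same component of $U$ as
$S\setminus Q_+$.

Put $t_0=1-\tau_0$, and let $\theta_1\in Q_+$ have coordinate $q^*$. By
Lemma~\ref{flat}(3) and the inverse function theorem, there is a point
$\theta_2\in Q_+$ which satisfies (3) and whose coordinate tends to $0$ with
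$\delta$. The coordinate of $z_0(\theta_2)$ tends to $F_1(0)=0$, so (2) holds
for small $\delta$ as well.

\medskip
We fix this $h$ from now on. The trajectories labelled $\theta_1$ and
$\theta_2$ meet, but we want those labelled $\theta_1$ and $-\theta_1$ to meet.
Property (2) lets us change the labels before the free motion begins.

\begin{lem}\label{model}
There is a smooth Hamiltonian on $T^*S$ of the form
\[
K^0_s(x,p)=\tfrac12\alpha(s)|p|^2+\langle p,A_s(x)\rangle-V_s(x),
\qquad 0\leq s\leq 3,
\]
where $\alpha\geq 0$ and $\alpha,A,V$ vanish for $s\leq 1$ and near $s=3$, with
the following properties. Let $(Y_s(\theta),P_s(\theta))$ be the solution of
Hamilton's equations that starts at $\Lambda^h(\theta)$. Then
\begin{enumerate}
\item $|P_s(\theta)|\leq\max|\nabla h|$ for all $s$ and $\theta$.
\item $Y_3$ is a diffeomorphism.
\item For some $s_0\in(2,3)$ we have $Y_{s_0}(\theta_1)=Y_{s_0}(-\theta_1)$,
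and in a chart about this point the map
$\theta\mapsto Y_{s_0}(\theta)-Y_{s_0}(-\theta)$ has invertible derivative at
$\theta_1$.
\end{enumerate}
\end{lem}

{\bf Proof:} Let $U_0$ be the component of $U$ in Lemma~\ref{sphere}, with the
point $z_0(\theta_1)$ removed if it lies there. As $m\geq 2$, the set $U_0$ is
connected. It still contains $z_0(-\theta_1)$ and $z_0(\theta_2)$, because each
of these has only one preimage. Choose an isotopy $\Phi_s$, $1\leq s\leq 2$,
which starts at the identity, is stationary near both ends, is compactly
supported in $U_0$, and carries $z_0(-\theta_1)$ to $z_0(\theta_2)$. Let $A_s$
generate it, and put $V_s=\eta(A_s)$. Extend both by zero. Let $\alpha\geq 0$
be supported in $(2,3)$ with integral 1.

For $1\leq s\leq 2$ the Hamiltonian is $\langle p-\eta,A_s\rangle$. Since
$\eta$ is closed, its equations in coordinates are
\[
\frac{dx}{ds}=A_s(x),\qquad
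\frac{d}{ds}(p-\eta)_i=-\sum_l(p-\eta)_l\,\partial_iA_s^l .
\]
So the flow preserves $\Lambda^h(S)$. At time 2 the solution labelled $\theta$
is at $\Lambda^h(j(\theta))$, where $j$ is the diffeomorphism of $S$ equal to
$z_0^{-1}\Phi_2z_0$ on $z_0^{-1}(U_0)$ and to the identity elsewhere. Note that
$j$ is the identity near $\theta_1$, and that $j(-\theta_1)=\theta_2$. For
$s\geq 2$ the motion is free, and
\[
Y_s=z_{t(s)}\circ j,\qquad t(s)=\int_2^s\alpha .
\]
This gives (1) and (2).

Choose $s_0$ with $t(s_0)=t_0$. Near $\theta_1$, the map in (3) is
$z_{t_0}(\theta)-z_{t_0}(j(-\theta))$. It vanishes at $\theta_1$, and its
derivative there has the form $L_1-L_2$ with $L_2$ invertible. We are free to
end the isotopy with a local dilation about $z_0(\theta_2)$ by any factor
$\lambda>1$. This changes the derivative to $L_1-\lambda L_2$, which is
invertible for large $\lambda$.

\section{Convex collars}

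We now realize the system of Lemma~\ref{model}, up to a small error, by
geodesics crossing a collar attached to $B$. The level spheres of the collar
will be strictly convex, so that no geodesic can be trapped in it.

Form a ball $D$ by attaching $S\times[0,3]$ to $B$, identifying $(x,s)$ with
$(1+s)x\in\R^n$. Let $\sigma$ be the square of the Euclidean norm on $D$, so
that $\sigma=(1+s)^2$ on the collar. We keep the Euclidean metric on $B$, and
on the collar we use metrics of the form
\begin{equation}\label{metric}
N(s,x)^2ds^2+R(s)^2\,|dx-A_s(x)\,ds|^2 .
\end{equation}
Here $A$ is the vector field of Lemma~\ref{model}, and $N$ and $R$ are positive
with $N=1$ and $R=1+s$ near $s=0$. The resulting metric on $D$ is smooth. The
unit normal to a level sphere is $(\partial_s+A_s)/N$, so the second
fundamental form of that sphere is $R^2/2N$ times the left side of
\begin{equation}\label{convex}
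2(R'/R)\,g_0+\mathcal{L}_{A_s}g_0>0 .
\end{equation}
If (\ref{convex}) holds, then along any geodesic segment in $D$ every critical
point of $\sigma$ is a nondegenerate minimum. Observe that (\ref{convex}) does
not involve $N$.

A covector $\xi\,ds+p$ has squared norm
$(\xi+\langle p,A_s\rangle)^2/N^2+|p|^2/R^2$. So the unit covectors along whose
geodesics $s$ is increasing are those with $|p|<R$ and $\xi=-K_s(x,p)$, where
\[
K_s(x,p)=\langle p,A_s(x)\rangle-N\sqrt{1-|p|^2/R^2}.
\]
When these geodesics are parametrized by $s$, they are the solutions of
Hamilton's equations for $K_s$, see \cite[\S45]{A}. We continue each line
$\ell^u_\theta$ forward into the collar as a geodesic, keeping the same name.
This is the solution that starts at $\Lambda^u(\theta)$, and we denote its
position on level $s$ by $y^u_s(\theta)$.

\begin{lem}\label{collar}
There is a metric (\ref{metric}) satisfying (\ref{convex}) for which every
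$\ell^h_\theta$ crosses all the levels transversely and $y^h_3$ is a
diffeomorphism. Moreover, there are infinitely many $\theta$ for which the
geodesic $\ell^h_\theta$, continued in both directions, crosses itself in the
interior of $D$.
\end{lem}

{\bf Proof:} Given a small $\epsilon>0$, choose a smooth positive function $a$
on $[0,3]$ with $a=(1+s)^{-2}$ near $0$ and $\int_0^3a<\epsilon$. Next choose
$R$ with $R=1+s$ near $0$ and $R'>0$ everywhere. We take $R$ and $R'/R$ so
large on $[1,3]$ that (\ref{convex}) holds, $R>1/\epsilon$, and
$aR^2>\max|V|$ there. Put
\[
N=(\alpha+a)R^2+V .
\]
Then $N$ is positive, and $N=1$ near $s=0$. Writing
$T=R^2\bigl(1-\sqrt{1-|p|^2/R^2}\bigr)$, we find that
\[
K_s=K^0_s-(\alpha+a)R^2+E_s,\qquad
E_s=aT+\alpha\bigl(T-\tfrac12|p|^2\bigr)+VT/R^2 .
\]
The term $(\alpha+a)R^2$ depends only on $s$ and does not affect the motion. On
the set $|p|\leq 1/2$, the function $T$ is bounded in $C^2$ uniformly for
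$R\geq 1$, and $T-\frac12|p|^2$ is $O(R^{-2})$ in $C^2$. Since $\alpha$ and $V$
are fixed and vanish for $s\leq 1$, it follows that
$\int_0^3\|E_s\|_{C^2}\,ds=O(\epsilon)$ on this set.

Apply Gronwall's inequality to Hamilton's equations and to their linearization.
By Lemma~\ref{model}(1), the solutions starting on $\Lambda^h(S)$ remain in
$|p|<1/2$ for small $\epsilon$, and $y^h_s\to Y_s$ in $C^1$ as $\epsilon\to 0$.
So we can fix $\epsilon$ such that $y^h_3$ is a diffeomorphism and
$y^h_{s_0}(\theta)-y^h_{s_0}(-\theta)$ has a zero at which its derivative is
invertible. The implicit function theorem gives a smooth curve $\theta(s)$,
defined for $s$ near $s_0$, with
\[
y^h_s(\theta(s))=y^h_s(-\theta(s)).
\]

As $h$ is odd, the forward halves of $\ell^h_\theta$ and $\ell^h_{-\theta}$ are
the two halves of a single geodesic. Where they meet on a level $s$, both have
$s$ increasing, so their velocities are not opposite. Nor are the velocities
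equal, since following them back would give
$\Lambda^h(\theta)=\Lambda^h(-\theta)$, although the two lines leave $B$ in
opposite directions. Hence the geodesic crosses itself. In particular its two
halves cannot share an arc, so the curve $\theta(s)$ is not constant and takes
infinitely many values.

\begin{lem}\label{ball}
There is a metric on $D$ with the following properties.
\begin{enumerate}
\item Along any geodesic segment, every critical point of $\sigma$ is a
nondegenerate minimum.
\item Near $\partial D$ the metric is $dr^2+f(r)^2g_0$, where $r$ is an
increasing function of $s$ and $f'>0$.
\item Every orthogonal chord crosses itself.
\end{enumerate}
\end{lem}

{\bf Proof:} Start with the metric of Lemma~\ref{collar}, and select $n$ of the
points $\theta$ found there, no two equal or antipodal. A quadratic form with
distinct eigenvalues defines a function on $\R P^m$ with exactly $n$ critical
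points, and a diffeomorphism moves these to any $n$ given points. So there is a
smooth even function $k$ on $S$ whose critical points are precisely the
selected points and their antipodes.

Choose $s_1<3$ above the levels of the $n$ crossings, and so close to 3 that
for $s_1\leq s\leq 3$ we have $A_s=0$ and $y^h_s$ is a diffeomorphism. Scale
$k$ down so that, for $u=h+k$, we still have $|\nabla u|<1/2$, every
$\ell^u_\theta$ crosses all the levels transversely, and $y^u_s$ is a
diffeomorphism for $s_1\leq s\leq 3$.

The geodesics $\ell^u_\theta$ now foliate the shell $S\times[s_1,3]$, so
$\varphi=\tau-u(\theta)$ is a smooth function there. By the first variation
formula, (\ref{normal}) continues to hold along these geodesics outside $B$.
It says that the gradient of $\varphi$ is $\partial_\tau\ell^u$. Hence
\[
\frac{(\partial_s\varphi)^2}{N^2}+\frac{|d_x\varphi|^2}{R^2}=1,
\qquad \partial_s\varphi>0 .
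\]
Choose a smooth function $\chi(s)\in[0,1]$ which equals 1 near $s_1$ and 0 near
3. Choose a smooth nondecreasing function $\omega(s)$ which vanishes near $s_1$
and has $\omega'>|\chi'|\max|\varphi|$ wherever $\chi<1$. Then
$\tilde\varphi=\chi\varphi+\omega$ satisfies $\partial_s\tilde\varphi>0$ and
$|d_x\tilde\varphi|<R$. On the shell, replace $N$ by
\[
\tilde N=\frac{\partial_s\tilde\varphi}{\sqrt{1-|d_x\tilde\varphi|^2/R^2}} .
\]
This agrees with $N$ near $s_1$, so the new metric is smooth. Condition
(\ref{convex}) is unaffected, which gives (1). Near $s=3$ we have
$\tilde N=\omega'(s)$, which gives (2) with $r=\omega(s)$.

In the new metric $|d\tilde\varphi|=1$, so the gradient curves of
$\tilde\varphi$ are geodesic segments. They cross the levels transversely, they
are the normals to $\partial D$ near $s=3$, and they are the $\ell^u_\theta$
near $s=s_1$. Thus any geodesic that meets $\partial D$ orthogonally, when
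followed inward, enters $B$ along the reverse of some line $\ell^u_\theta$.

Now consider an orthogonal chord. By (1) it meets $B$ in a single segment.
Following it inward from each end, we see that this segment lies on a line
$\ell^u_\theta$ whose reverse is also a line of the family. Therefore
$\nabla k(\theta)=0$. So $\theta$ or $-\theta$ is one of the selected points,
and $\ell^u_{\pm\theta}=\ell^h_{\pm\theta}$. This geodesic crosses itself below
level $s_1$, where the metric was not changed. This proves (3).

\section{The Main Result}

It remains to attach an end to the ball of Lemma~\ref{ball}.

\begin{thm}
For every $n\geq 3$, there is a complete Riemannian metric of finite volume on
$\R^n$, containing a totally geodesic hypersurface $\Sigma$ isometric to a
round sphere, such that each geodesic satisfies exactly one of the following:
\begin{enumerate}
\item It is a great circle of $\Sigma$.
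\item It crosses itself.
\end{enumerate}
In particular, no geodesic is injective.
\end{thm}

{\bf Proof:} Give $D$ the metric of Lemma~\ref{ball}, and let $r_0$ be the
value of $r$ on $\partial D$. Form $M$ by attaching $S\times[r_0,\infty)$ with
the metric $dr^2+f(r)^2g_0$, where $f$ is extended smoothly as follows. Choose
$r_1>r_0$ and $f_1>f(r_0)$. We require that $f'>0$ on $[r_0,r_1)$, and that
\[
f(r)=\frac{f_1}{\cosh\bigl((r-r_1)/3f_1\bigr)}
\]
near $r_1$ and for all $r\geq r_1$. Then $M$ is diffeomorphic to $\R^n$, is
complete, and has finite volume. The sphere $\Sigma=\{r=r_1\}$ is round and
totally geodesic. Let $M_+$ be the region $r>r_1$. There we have
\begin{equation}\label{slope}
0<-f'=\frac{f}{3f_1}\sqrt{1-f^2/f_1^2}\leq\frac13\sqrt{1-f^2/f_1^2}.
\end{equation}

Extend $\sigma$ smoothly to $M$ as a function of $r$ with positive derivative.
Since $f'>0$ on $[r_0,r_1)$, property (1) of Lemma~\ref{ball} holds throughout
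the open ball bounded by $\Sigma$. A geodesic segment in the region $r\geq r_0$
is either radial or lies over a great circle of $S$. If $\vartheta$ is the
angle along that circle, Clairaut's integral $b=f^2\dot\vartheta\geq 0$ is
constant, with $b=0$ in the radial case, and
\[
\dot r^2+b^2/f^2=1,\qquad \ddot r=b^2f'/f^3 .
\]

Let $\gamma$ be a geodesic not contained in $\Sigma$. We claim that each half
of $\gamma$ meets $M_+$. Suppose instead that $\gamma(t)\notin M_+$ for all
$t\geq 0$. Then $\gamma$ cannot meet $\Sigma$ at a positive time, since it
would be tangent to $\Sigma$ and so contained in it. Hence $\sigma\circ\gamma$
has at most one critical point for $t>0$, and it tends to a limit. By
compactness, a sequence of time translates of $\gamma$ converges to a geodesic
on which $\sigma$ is constant. Such a geodesic must lie in $\Sigma$, and so has
$b=f_1$. It follows that $\gamma$ eventually stays in the region $r_0<r<r_1$,
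and that its own constant $b$ equals $f_1$. But $b\leq f<f_1$ in that region.
This proves the claim. We distinguish two cases, according to the way $\gamma$
travels in $M_+$.

{\bf Case 1:} At some time $\gamma$ is in $M_+$ and is not radial. Then
$0<b<f_1$. Follow $\gamma$ in a direction in which $r$ is not decreasing. Since
$f\geq b$ along $\gamma$ and $f\to 0$ at infinity, $r$ stays bounded, and
$\ddot r$ stays below a negative constant until $\dot r$ vanishes. So $r$
reaches a maximum $r_b$, with $f(r_b)=b$. The geodesic is symmetric about this
turning point, and on each side it descends monotonically to $\Sigma$. By
(\ref{slope}), the angle swept out on each side is
\[
\int_{r_1}^{r_b}\frac{b\,dr}{f\sqrt{f^2-b^2}}
\;\geq\;3\int_b^{f_1}\frac{b\,df}{f\sqrt{1-f^2/f_1^2}\,\sqrt{f^2-b^2}}
\;=\;\frac{3\pi}{2},
\]
where the last integral is evaluated by substituting $v=f^{-2}$. The two points
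at angles $\pi$ and $-\pi$ from the turning point therefore both lie in $M_+$,
and by symmetry they coincide. At these two points $\dot\vartheta$ has the same
positive value, while $\dot r$ has opposite nonzero values. Thus $\gamma$
crosses itself.

{\bf Case 2:} The geodesic $\gamma$ is radial whenever it is in $M_+$. Start at
a point of $\gamma$ in $M_+$ and move in the direction of decreasing $r$. The
geodesic passes radially through $\Sigma$ and enters $D$ orthogonally. By the
claim, it later returns to $M_+$. At its first return it is radial again, so it
has come from $\partial D$ along a normal. Between these two passages through
$\Sigma$, the function $\sigma\circ\gamma$ has only one critical point. Hence
the part of $\gamma$ in $D$ during this time is a single segment, and that
segment is an orthogonal chord. By Lemma~\ref{ball}, it crosses itself.

So every geodesic not contained in $\Sigma$ crosses itself. Those contained in
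$\Sigma$ are great circles, which are periodic and do not cross themselves.
This finishes the proof.

\begin{thebibliography}{99}

\bibitem{AHS} C. Adams, J. Hass and P. Scott, Simple closed geodesics in
hyperbolic 3-manifolds, Bull. London Math. Soc. 31 (1999), 81--86.

\bibitem{A} V. I. Arnold, Mathematical Methods of Classical Mechanics, second
edition, Graduate Texts in Mathematics 60, Springer-Verlag, New York, 1989.

\bibitem{B} V. Bangert, On the existence of escaping geodesics, Comment. Math.
Helv. 56 (1981), 59--65.

\bibitem{BS} V. Bangert and S. Suhr, A Riemannian plane with only two injective
geodesics, arXiv:2208.08475.

\bibitem{Bos} W. Bos, Kritische Sehnen auf Riemannschen
Elementarraumst\"ucken, Math. Ann. 151 (1963), 431--451.

\bibitem{CD} A. Carlotto and C. De Lellis, Min-max embedded geodesic lines in
asymptotically conical surfaces, arXiv:1610.09147.

\bibitem{CV} S. Cohn-Vossen, Totalkr\"ummung und geod\"atische Linien auf
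einfachzusammenh\"angenden offenen vollst\"andigen Fl\"achenst\"ucken, Mat.
Sbornik 1(43) (1936), 139--164.

\bibitem{GGP} R. Giamb\`o, F. Giannoni and P. Piccione, Functions on the sphere
with critical points in pairs and orthogonal geodesic chords, arXiv:1503.06176.

\bibitem{Ko} D. Ko, Existence and Morse index of two free boundary embedded
geodesics on Riemannian 2-disks with convex boundary, preprint, 2023.

\bibitem{LPS} E. Longa, P. Piccione and R. Santos, Zoll manifolds with
boundary, arXiv:2510.26725.

\bibitem{Ra} H.-B. Rademacher, Geodesic loops and orthogonal geodesic chords
without self-intersections, arXiv:2407.02905.

\end{thebibliography}
\end{document}
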